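# Four different Borel envelopes of a C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the monotone sequential closure of a C\*-algebra in its bidual need not be weakly sequentially closed. This answers a problem of Pedersen. More precisely, for every separable C\*-algebra not of type I, the monotone, strong and weak sequential closures are pairwise different. The weak sequential closure also omits a strongly affine element of Baire class two. For separable type I algebras all these envelopes coincide.

## 1. Introduction

Let $A$ be a separable C\*-algebra, and let $A^{**}$ act on the universal Hilbert space. There are four natural analogues of the bounded Borel functions:
$$\mathcal B^m(A)\subseteq\mathcal B^s(A)\subseteq\mathcal B^w(A)\subseteq\mathcal B^a(A).$$

- $\mathcal B^m(A)$ is Pedersen's envelope. Its self-adjoint part is the smallest set containing $A_{sa}$ and closed under limits of bounded monotone sequences.
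- $\mathcal B^s(A)$ is the smallest strongly sequentially closed set containing $A$.
- $\mathcal B^w(A)$ is the smallest weakly sequentially closed set containing $A$. This is Davies' $\Sigma^*$-envelope, a C\*-algebra [5]. It is also the union of the intrinsic Baire classes of [1].
- $\mathcal B^a(A)$ consists of the elements that are Borel on the weak\* compact dual unit ball and *strongly affine*, that is, satisfy the barycentric formula there.

**Previous results.** Pedersen proved that $\mathcal B^m(A)$ is a C\*-algebra and that $\mathcal B^m(A)=\mathcal B^w(A)$ if $A$ is of type I [10; 11, §6.3]. Whether equality always holds is the problem discussed in [11, 4.5.14] and [12, §5.3.1]. Bearden [2, Note 2.9] lists it as open, together with the questions whether $\mathcal B^m=\mathcal B^s$ and whether $\mathcal B^s=\mathcal B^w$.

Concerning the last inclusion, Talagrand [13] constructed a separable Banach space with a strongly affine Baire-two functional outside all intrinsic Baire classes. Ludvík and Spurný [8, Theorem 1.4] showed that this cannot happen in a real $L_1$-predual. Answering a question from [1], they later showed that the *second* intrinsic class of the CAR algebra differs from its second Baire class [9]. That result does not separate $\mathcal B^w$ from $\mathcal B^a$.

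We settle all these comparisons for separable algebras.

**Theorem A.** *Let $A$ be the CAR algebra.*

1. *There are projections $T_n\in A$ converging strongly in $A^{**}$ to a projection $x$ with $\operatorname{dist}(x,\mathcal B^m(A))\ge\frac12$.*
2. *There are self-adjoint contractions $V_n\in A$ converging weakly in $A^{**}$ to an element $v$ with $\operatorname{dist}(v,\mathcal B^s(A))\ge\frac12$.*
3. *There is a projection $f\in\mathcal B^a(A)$, of Baire class two on the dual ball, with $\operatorname{dist}(f,\mathcal B^w(A))\ge\frac12$.*

**Theorem B.** *If a separable C\*-algebra is of type I, its four envelopes coincide. Otherwise all three inclusions are strict, and the last is witnessed by an element of Baire class two.*

Class two is optimal, since a Baire-one element of a bidual is a weak\* limit of a sequence from the space [1, Theorem II.1.2].

**Method.** In §5.3 we use the result of [8] that the class of a strongly affine element can be tested on the closure of the extreme points. In [8, Lemma 4.5], an induction along the Baire hierarchy attaches to each function a companion satisfying a mean-value identity on a large set, which depends on the function. Our proofs of the lower bounds resemble this scheme. Each kind of sequential limit has its own large sets, and we construct pure states inside them. As in [8], measurable selection, the barycentric formula and norm-one projections then transfer the results.

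Two ideas are borrowed. The ordinal descent in §2 is modelled on proofs of the Galvin–Prikry theorem [6]. Inserting generic words with small probability, as in §§4–5, comes from Blackwell [3]. Here the insertion is a superposition rather than a mixture.

**Conventions.** States are identified with their normal extensions to $A^{**}$. For a unit vector $\xi$, we write $\omega_\xi$ for its vector state and $P_\xi$ for its rank-one projection. For sets of integers, $F<F'$ means $\max F<\min F'$. Standard descriptive set theory is taken from [7].

**Lemma 1.1.** *Let $(Q_n)$ be a sequence of projections. If $y'y=y$ for any two of its weak cluster points $y,y'$, then it converges strongly to a projection.*

*Proof.* Taking adjoints and interchanging $y,y'$ gives $y=yy'=y'$. So the cluster point is unique, and it is a projection. Weak convergence of projections to a projection is strong. ∎

## 2. A strong limit outside the monotone envelope

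Write $A=\bigotimes_{n\ge1}M_2$. It acts on the Hilbert space $H$ with orthonormal basis $(e_u)$, indexed by the finite sets $u\subset\mathbb N$. Identify the algebra $A_n$ of the first $n$ factors with the operators on $\operatorname{span}\{e_u:u\subseteq[1,n]\}$.

Define $N_n\in A_n$ by $N_ne_u=|u\cap[1,n]|\,e_u$. Its spectral projections are written $[N_n=k]$ and $[N_n>k]$. For finite $F$, define the unitary $X_F\in A$ by $X_Fe_u=e_{u\triangle F}$.

### 2.1. The projection

If $s$ is a finite sequence of finite sequences of finite subsets of $\mathbb N$, let $d(s)$ be the largest integer occurring in it, or $0$ if none occurs. On this countable set fix an injective function $c$ with positive integer values such that $c(s)>d(s)$.

We recursively define *plans* $s$, integers $L(s)\le d(s)$, and unit vectors $\xi_s$. The empty sequence is a plan, with $L(\emptyset)=0$ and $\xi_\emptyset=e_\emptyset$. Given a plan $s$, put
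$$m=c(s),\qquad \ell=c(s)-L(s)\ge1 .$$
For any sets $F_1<\dots<F_m$ of size $\ell$ to the right of $d(s)$, the sequence $t=s^\frown(F_1,\dots,F_m)$ is a plan, called a *child* of $s$. Set
$$L(t)=c(s),\qquad \xi_t=m^{-1/2}\sum_{i=1}^mX_{F_i}\xi_s .$$
Thus $\xi_t$ is a combination of vectors $e_u$ with $u\subseteq[1,d(t)]$ and $|u|=L(t)$. Note that $c(t)>c(s)$, and that only finitely many plans satisfy $d(s)\le n$.

Let $p_s\in A_{d(s)}$ be the rank-one projection onto $\xi_s$, with $p_\emptyset=1$. It commutes with $N_n$ for $n\ge d(s)$. Hence
$$T_n=\sum_{c(s)\le n}p_s\,[N_n=c(s)]$$
is a projection in $A_n$ commuting with all $N_{n'}$, $n'\ge n$.

Let $t$ be a plan with $d(t)>n$. Let $s,s'$ be the consecutive initial segments of $t$ with $d(s)\le n<d(s')$. We claim that
$$[N_n>c(s)]\xi_t=0,\qquad\text{and}\qquad \|(1-T_n)\xi_t\|\le c(s)^{-1/2}\ \text{ if }s\ne\emptyset. \tag{2.1}$$
The first statement holds because $L(s')=c(s)$. For the second, split $\xi_t$ into $c(s)$ summands $\zeta_i$ of norm $c(s)^{-1/2}$, according to the set $F_i$ used in passing from $s$ to $s'$.

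- If $\max F_i\le n$, then $N_n\zeta_i=c(s)\zeta_i$ and $p_s\zeta_i=\zeta_i$.
- If $\min F_i>n$, then $N_n\zeta_i=c(s^-)\zeta_i$ and $p_{s^-}\zeta_i=\zeta_i$, where $s^-$ is the parent of $s$.

In both cases $T_n\zeta_i=\zeta_i$. At most one index $i$ falls under neither case, which proves (2.1).

**Lemma 2.1.** *The sequence $(T_n)$ converges strongly in $A^{**}$ to a projection $x$.*

*Proof.* Let $z_k$ be the strong limit of $[N_n=k]$ as $n\to\infty$, and put $z=1-\sum_kz_k$. These projections commute with every $T_n$. The sequence $T_nz_k$ converges strongly to $p_sz_k$ if $k=c(s)$ for a plan $s$, and to $0$ otherwise. It remains to treat $T_nz$.

Fix $C\ge c(\emptyset)$ and $n$. By (2.1), every plan $t$ with $d(t)>n$ satisfies
$$\|[N_n>C](1-T_n)p_t\|\le C^{-1/2}.$$
For $n'\ge n$, the operator $[N_n>C](1-T_n)T_{n'}$ is block diagonal with respect to $N_{n'}$. For each of the finitely many plans with $d(t)\le n$, we have $[N_{n'}=c(t)]z\to0$ strongly. So every weak cluster point $y$ of $(T_{n'}z)$ satisfies
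$$\|[N_n>C](1-T_n)y\|\le C^{-1/2}.$$
Now let $T_nz$ tend along a subnet to any cluster point $y'$. Since $[N_n>C]z\to z$ strongly, we obtain $\|y-y'y\|\le C^{-1/2}$. As $C$ is arbitrary, Lemma 1.1 applies. ∎

A *branch* is a sequence $g=(s_0,s_1,\dots)$ with $s_0=\emptyset$ and each $s_{j+1}$ a child of $s_j$. It defines a pure product state $\varphi_g=\lim_j\omega_{\xi_{s_j}}$ of $A$. An infinite set $Y\subseteq\mathbb N$ defines the pure state $\varphi_Y=\lim_n\omega_{e_{Y\cap[1,n]}}$. We have
$$\varphi_g(x)=1,\qquad\varphi_Y(x)=0. \tag{2.2}$$
The first equality follows from (2.1). For the second, suppose $n$ is large and $\varphi_Y(T_n)\ne0$. Then there is a plan $s\neq\emptyset$ with $c(s)=|Y\cap[1,n]|$, and
$$0<\varphi_Y(T_n)=|\langle\xi_s,e_{Y\cap[1,d(s)]}\rangle|^2\le\frac1{L(s)}=\frac1{|Y\cap[1,d(s)]|}.$$
As $n\to\infty$ we have $c(s)\to\infty$, hence $d(s)\to\infty$, and the bound tends to zero.

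### 2.2. Harmonic companions

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For $h\in B(H)$ define the weak limit
$$\Phi(h)=\lim_{p\to\mathcal U}X_{\{p\}}hX_{\{p\}}.$$
The map $\Phi$ is unital and positive, and it fixes $A$. Call a self-adjoint $h$ *superharmonic* if $\Phi h\le h$, and *harmonic* if $\Phi h=h$.

**Lemma 2.2.** *Let $\xi\in H$ be a finitely supported unit vector and $\mathcal D$ a finite set of superharmonic operators. Let $\ell,m\ge1$ and $\delta>0$. There are sets $F_1<\dots<F_m$ of size $\ell$, as far to the right as desired, such that $\xi'=m^{-1/2}\sum_iX_{F_i}\xi$ is a unit vector and*
$$\omega_{\xi'}(h)\le\omega_\xi(\Phi h)+\delta\qquad(h\in\mathcal D).$$

*Proof.* For $h\in\mathcal D$,
$$\lim_{p_1\to\mathcal U}\cdots\lim_{p_\ell\to\mathcal U}\omega_{X_{\{p_1,\dots,p_\ell\}}\xi}(h)=\omega_\xi(\Phi^\ell h)\le\omega_\xi(\Phi h).$$
Also $X_F\xi\to0$ weakly as $\min F\to\infty$. So we can choose the $F_i$ successively, beyond all sites occurring in $\xi$, such that for $h\in\mathcal D$ and $i'<i$,
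$$\omega_{X_{F_i}\xi}(h)\le\omega_\xi(\Phi h)+\delta/2,\qquad|\langle hX_{F_i}\xi,X_{F_{i'}}\xi\rangle|\le\delta/(2m).$$
Expanding $\omega_{\xi'}(h)$ gives the result. ∎

A *rule* $\sigma$ assigns a finite set of superharmonic operators to each finite sequence of unit vectors of $H$. A *path* is an infinite sequence $(\xi_j)_{j\ge0}$ of unit vectors, and we write $\omega_j=\omega_{\xi_j}$. The path *follows* $\sigma$ if, for all sufficiently large $j$,
$$\omega_{j+1}(h)\le\omega_j(\Phi h)+2^{-j}\qquad\text{for all }h\in\bigcup_{i\le j}\sigma(\xi_0,\dots,\xi_i). \tag{2.3}$$
Countably many rules can be merged into one: at time $j$, include everything prescribed up to that time by the first $j$ rules.

If (2.3) applies to $h$ for all $j\ge J$, then $\omega_j(h)+2^{1-j}$ is nonincreasing from $J$ on. Hence
$$\lim_j\omega_j(h)\ \text{ exists and is at most }\ \omega_J(h)+2^{1-J}. \tag{2.4}$$

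Call a harmonic $h$ a *companion* of $b\in A^{**}_{sa}$ if there is a rule with the following property. Along every path following it, $\omega_j|_A$ converges weak\* to a state $\varphi$, and $\omega_j(h)\to\varphi(b)$.

Given such an $h$, a finitely supported unit vector $\xi_0$ and $\delta>0$, repeated use of Lemma 2.2 produces a path following the rule with
$$|\varphi(b)-\omega_{\xi_0}(h)|\le\delta. \tag{2.5}$$
Indeed, include $\pm h$ in $\mathcal D$ at each step and use sufficiently small summable errors. The parameters $\ell,m$ may be chosen freely at each step.

We can do this for two elements at once. It follows that if $h,h'$ are companions of $b,b'$ and $b\le b'$, then $h\le h'$.

**Proposition 2.3.** *Every self-adjoint $b\in\mathcal B^m(A)$ has a companion.*

*Proof.* Each $a\in A_{sa}$ is its own companion: merge the constant rules given by a dense sequence in $A_{sa}$, and use (2.4). If $h$ is a companion of $b$, then $-h$ is one of $-b$. So it suffices to consider a bounded sequence $b_n\downarrow b$ with companions $h_n$.

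By order preservation, $(h_n)$ is bounded and decreasing. In $B(H)$ define
$$r_0=\inf_nh_n,\qquad r_{\alpha+1}=\Phi r_\alpha,\qquad r_\lambda=\inf_{\alpha<\lambda}r_\alpha\quad(\lambda\text{ a limit ordinal}).$$
By induction these operators are superharmonic, decreasing, and bounded below by a fixed scalar. They therefore stabilize at a harmonic operator $h=r_\gamma$.

For each unit vector $\xi$, integer $j$ and ordinal $0<\alpha\le\gamma$, choose $\beta=\beta(\alpha,\xi,j)<\alpha$ with
$$\omega_\xi(r_{\beta+1})\le\omega_\xi(r_\alpha)+2^{-j}.$$
For successor $\alpha$ take its predecessor, and for limit $\alpha$ use strong convergence. Put $\beta(0,\xi,j)=0$. Also choose $n(\xi,j)$ with $\omega_\xi(h_{n(\xi,j)})\le\omega_\xi(r_0)+2^{-j}$.

Along a path, define $\alpha^k_k=\gamma$ and $\alpha^k_{j+1}=\beta(\alpha^k_j,\xi_j,j)$ for $j\ge k$. Then
$$(\xi_0,\dots,\xi_j)\longmapsto\{h,\ h_{n(\xi_j,j)}\}\cup\{r_{\alpha^k_{j+1}}:k\le j\}$$
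is a rule. Merge it with the rules for all the $b_n$. Consider a path following the merged rule, with limit state $\varphi$. Since $h\le h_n$ for every $n$, we have $\lim_j\omega_j(h)\le\varphi(b)$.

For the reverse inequality, take $k$ so large that (2.3) holds for all $j\ge k$. As long as $\alpha_j^k>0$,
$$\omega_{j+1}(r_{\alpha^k_{j+1}})\le\omega_j(r_{\alpha^k_j})+2^{1-j}.$$
The ordinals decrease strictly, so they reach $0$ at some time $J\ge k$. Thus $\omega_J(r_0)\le\omega_k(h)+2^{2-k}$. With $n=n(\xi_J,J)$, (2.4) gives
$$\varphi(b)\le\varphi(b_n)=\lim_j\omega_j(h_n)\le\omega_J(r_0)+3\cdot2^{-J}\le\omega_k(h)+2^{3-k}.$$
Letting $k\to\infty$ shows that $h$ is a companion of $b$. ∎

**Proof of Theorem A(1).** Let $b\in\mathcal B^m(A)$ be self-adjoint, and apply (2.5) twice with $\xi_0=e_\emptyset$. Choosing $\ell,m$ as prescribed by the plans produces a state $\varphi_g$. Choosing $\ell=m=1$ throughout produces a state $\varphi_Y$. Then $|\varphi_g(b)-\varphi_Y(b)|\le2\delta$, so (2.2) gives $\|x-b\|\ge\frac12-\delta$ for every $\delta>0$. For general $b$, take the real part. ∎

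## 3. Continuity properties of the strong and weak envelopes

In §§3–5 we realize the CAR algebra as $A=\bigotimes_{n\ge1}B(H_n)$, where $H_n$ has an orthonormal basis of *letters* $0,\dots,2^n-1$. Let $E_n^l$ be the projection onto letter $l$ at site $n$. For a finite interval $I$, put $H_I=\bigotimes_{n\in I}H_n$ and $A_I=B(H_I)\subset A$.

A *word* on $I$ is a unit vector of $H_I$ that has letter $0$ at the first site and is the normalization of a vector with coordinates in $\mathbb Q+i\mathbb Q$. There are countably many words. A *prolongation* of $w$ is a word of the form $w\otimes\chi$, on an interval extended to the right.

A *pattern* $\tau$ is a sequence of words $w_k$ on intervals $I_1<I_2<\cdots$. Put $r_k=P_{w_k}\in A_{I_k}$. Define two families of projections.

- $\mathcal Q^s_N$ consists of the projections $\bigvee_{k=N}^Kr_k$, $K\ge N$.
- $\mathcal Q^w_N$ consists of the projections $\bigvee_{u\in\mathcal A}\prod_{k\in u}r_k$, where $\mathcal A$ is a finite family of nonempty finite subsets of $[N,\infty)$, any two of which intersect.

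For $*\in\{s,w\}$, let $Z^*(\tau)$ be the set of states $\varphi$ with $\sup_{q\in\mathcal Q_N^*}\varphi(q)=1$ for every $N$. Both sets $Z=Z^*(\tau)$ have the following properties.

**(Z1)** $Z$ is a $G_\delta$ set containing every state with $\varphi(r_k)=1$ for infinitely many $k$.

**(Z2)** If $\varphi\in Z$, all vector states of its GNS representation $\pi_\varphi$ lie in $Z$. Indeed, each local operator commutes with $\mathcal Q^*_N$ for large $N$, and $Z$ is norm closed.

**(Z3)** Say that $\tau'$ *refines* $\tau$ if, for each $N$, all but finitely many $r'_k$ lie below some $r_n$ with $n\ge N$. Then $Z^*(\tau')\subseteq Z^*(\tau)$. For $*=w$ this uses that the image of an intersecting family under a map is intersecting. Countably many patterns have a common refinement: form its $k$th word from one distant word of each of the first $k$ patterns, filling gaps with zeros.

**(Z4)** For a word $w$ on $(d,d']$ and a unit vector $\zeta\in H_{[1,d]}$, put
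$$Y(\zeta,w)=\{\psi\in Z:\psi(P_\zeta P_w)=1\}.$$
By (Z1) this is a nonempty Polish space. Every nonempty relatively open subset of it contains $Y(\zeta,w')$ for some prolongation $w'$ of $w$.

To see this, take $\psi_0$ in the open subset. For some $D>d'$, the subset contains every member of $Y(\zeta,w)$ sufficiently close to $\psi_0$ on $A_{[1,D]}$. On that algebra $\psi_0=\omega_{\zeta\otimes w}\otimes\rho$, for a state $\rho$ of $A_{(d',D]}$. Extend $\rho$ to a vector state on a longer interval, and approximate its vector by a normalized rational vector $\chi$. Then $w'=w\otimes\chi$ works.

We write $\|b\|_Z=\sup_{\varphi\in Z}\|\pi_\varphi(b)\|$ and $\|b\|_\psi=\psi(b^*b)^{1/2}$.

**Proposition 3.1.** *Let $*\in\{s,w\}$ and $b\in\mathcal B^*(A)$. Then $\psi\mapsto\psi(b)$ is continuous on $Z^*(\tau)$ for some pattern $\tau$.*

*Proof for $*=s$.* Call $b$ *good* on $Z=Z^s(\tau)$ if, for every $\varphi\in Z$ and $\delta>0$, there is $a\in A$ with $\|b-a\|_\psi<\delta$ for all $\psi\in Z$ near $\varphi$. The elements good on $Z$ form a vector space containing $A$. For such $b$, both $\psi(b)$ and $\|b\|_\psi$ are continuous on $Z$.

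It suffices to show that being good for some pattern is preserved by strong sequential limits $b_n\to b$. By (Z3), assume all $b_n$ are good on the same $Z=Z^s(\tau)$.

Fix a word $w$ on $(d,d']$, a unit vector $\zeta\in H_{[1,d]}$ and $\delta>0$. The closed sets
$$\{\psi\in Y(\zeta,w):\|b_n-b_{n'}\|_\psi\le\delta\text{ for all }n,n'\ge N\}$$
cover $Y(\zeta,w)$. Baire's theorem and goodness give $a_\zeta\in A$ with $\|b-a_\zeta\|_\psi\le2\delta$ on a nonempty open subset, hence on some $Y(\zeta,w')$.

Do this successively for all $\zeta$ in an orthonormal basis, prolonging the word each time. By (Z2), the final word $w'$ satisfies
$$\Big\|bP_{w'}-\sum_\zeta a_\zeta P_\zeta P_{w'}\Big\|_Z\le2\delta\dim H_{[1,d]}.$$
Here $\delta$ is arbitrary. Prolonging successively more distant words of $\tau$, we may therefore replace $\tau$ by a refinement for which there are $a_k\in A$ with $\|br_k-a_k\|_Z\le2^{-k}$.

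For $q=\bigvee_{k=N}^Kr_k$, put $a=\sum_{k=N}^Ka_k\prod_{N\le i<k}(1-r_i)$. Then
$$\|b-a\|_\psi\le2^{1-N}+\|b\|\,\psi(1-q)^{1/2}\qquad(\psi\in Z).$$
Given $\varphi\in Z$, choose $N$ large and then $q$ with $\varphi(1-q)$ small. This shows that $b$ is good.

*Proof for $*=w$.* It suffices to show that the asserted property passes to weak sequential limits $b_n\to b$. By (Z3), assume all $b_n$ are continuous on the same $Z=Z^w(\tau)$.

On each $Y(\zeta,w)$, the function $b$ is of Baire class one and so has a point of continuity. Choose finitely many unit vectors $\zeta$ whose states form a basis of $A_{[1,d]}^*$, and let $(a_\zeta)$ be the dual basis of $A_{[1,d]}$. Repeated use of (Z4) gives a prolongation $w'$ and scalars $\lambda_\zeta$ with $|\psi(b)-\lambda_\zeta|\le\delta$ on each $Y(\zeta,w')$.

Put $P=P_{w'}$. For $\varphi\in Z$, factor the space of $\pi_\varphi$ as $H_{[1,d]}\otimes H'$. By (Z2), the slice of $\pi_\varphi(PbP-\lambda_\zeta P)$ by $\omega_\zeta$ has numerical radius at most $\delta$, hence norm at most $2\delta$. Thus
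$$\Big\|PbP-\sum_\zeta\lambda_\zeta a_\zeta P\Big\|_Z\le2\delta\sum_\zeta\|a_\zeta\|.$$
After refining $\tau$ as before, there are $a_k\in A$ with $\|r_kbr_k-a_k\|_Z\le8^{-k}$.

Let $q\in\mathcal Q^w_N$ involve only indices in $[N,K]$. For $u\subseteq[N,k)$ put
$$d_{k,u}=r_k\prod_{i\in u}r_i\prod_{i\in[N,k)\setminus u}(1-r_i).$$
Consider the atoms of the Boolean algebra generated by $r_N,\dots,r_K$. Any two atoms below $q$ lie below a common $r_k$. Sorting pairs of atoms by the least such $k$ gives
$$qbq=\sum_{k=N}^K\ \sum_{\substack{u,u'\subseteq[N,k)\\u\cap u'=\emptyset}}q\,d_{k,u}\,b\,d_{k,u'}\,q .$$
The inner sum has at most $4^k$ terms. Replacing $b$ in these terms by $a_k$ gives $a\in A$ with $\|qbq-a\|_Z\le2^{1-N}$. Hence
$$|\psi(b)-\psi(a)|\le2^{1-N}+2\|b\|\,\psi(1-q)^{1/2}\qquad(\psi\in Z).$$
Choosing $N$ and $q$ as before proves continuity at every point of $Z$. ∎

**Corollary 3.2.** *Let $*\in\{s,w\}$ and $y\in A^{**}$. Suppose that:*

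- *$\psi(y)=0$ for every state $\psi$ with $\psi(E_n^0)=1$ for infinitely many $n$;*
- *for every pattern $\tau$, some $\varphi\in Z^*(\tau)$ has $\varphi(y)=1$.*

*Then $\operatorname{dist}(y,\mathcal B^*(A))\ge\frac12$.*

*Proof.* Given $b\in\mathcal B^*(A)$, take $\tau$ from Proposition 3.1, and then $\varphi$ from the hypothesis. Let $\psi_d$ be the product of $\varphi|_{A_{[1,d]}}$, the words of $\tau$ lying beyond $d$, and the letter $0$ at all remaining sites. Then $\psi_d\in Z^*(\tau)$, $\psi_d\to\varphi$ and $\psi_d(y)=0$. Since $\psi_d(b)\to\varphi(b)$, we get $2\|y-b\|\ge1$. ∎

### Notation for the next two constructions

We now use new trees of plans. Fix an injection $c$ from the finite sequences of finite sequences of words into $\mathbb N$, with $c(\emptyset)=1$. Require $c(s)$ to exceed every site occurring in $s$, and to exceed $c(s')$ for each proper initial segment $s'$.

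In both constructions, a child $t$ of a plan $s$ is obtained by appending one tuple of words. The number of words is prescribed, but the words are arbitrary, subject to lying on disjoint intervals to the right of $c(s)$. Write $|t|$ for the length of $t$, and put $J_t=(c(s),c(t)]$.

For a subset $u$ of the index set of the new tuple, let $\theta_{t,u}\in H_{J_t}$ be the product vector carrying the words indexed by $u$ and the letter $c(s)$ at every other site. These vectors are orthonormal, because each word begins with $0$.

## 4. A weak limit outside the strong envelope

Here each step appends one word. For $|t|=j\ge1$, put $\varepsilon_j=1/(j+2)$, $\beta_t=\theta_{t,\emptyset}$ and $\theta_t=\theta_{t,\{1\}}$. Define
$$\eta_t=\sqrt{1-\varepsilon_j}\,\beta_t+\sqrt{\varepsilon_j}\,\theta_t,\qquad
\eta_t^\perp=\sqrt{\varepsilon_j}\,\beta_t-\sqrt{1-\varepsilon_j}\,\theta_t,$$
$$\kappa_t=P_{\eta_t}-\tfrac1{j+1}P_{\eta_t^\perp}\in A_{J_t}.$$
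The coefficient is chosen so that $\langle\kappa_t\theta_t,\theta_t\rangle=0$. Equivalently,
$$(1-P_{\beta_t})\kappa_t(1-P_{\beta_t})=0. \tag{4.1}$$

Let $v_s$ be the product of the $\kappa_t$ over all nonempty initial segments $t$ of $s$. If $s$ extends $t$, let $p_{t,s}$ be the product of the $P_{\eta_{s'}}$ over the initial segments $s'$ of $s$ longer than $t$. For $n>c(s)$ put
$$R_{s,n}=\prod_{c(s)<i\le n}E_i^{c(s)},\qquad R_s=\lim_nR_{s,n}\in A^{**}.$$
Finally, set
$$V_n=\sum_{c(s)<n}v_sR_{s,n}.$$
The summands are supported on the orthogonal projections $E_n^{c(s)}$. So $V_n$ is a self-adjoint contraction in $A$.

**Lemma 4.1.** *The sequence $(V_n)$ converges weakly in $A^{**}$.*

*Proof.* Fix a state $\varphi$ and $\delta>0$. Choose integers $M_s>c(s)$ such that the projections $D_s=R_{s,M_s}-R_s$ satisfy
$$\sum_s\varphi(D_s)^{1/2}<\delta .$$
Let $\mathcal T$ be the subtree obtained by allowing, at each plan $s$, only the children $t$ with $c(t)\le M_s$. It is finitely branching. We divide the summands of $V_n$ into three groups.

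*Plans outside $\mathcal T$.* Each such plan extends a unique child $t\notin\mathcal T$ of some $s\in\mathcal T$. By (4.1), its summand $y$ satisfies
$$y=P_{\beta_t}y+(1-P_{\beta_t})yP_{\beta_t}.$$
We have $P_{\beta_t}\le R_{s,M_s}$, since $c(t)>M_s$. Moreover, $y$ is supported on a letter other than $c(s)$ at site $n$. Therefore $P_{\beta_t}y=D_sP_{\beta_t}y$ and $yP_{\beta_t}=yP_{\beta_t}D_s$.

For fixed $s$, the sum of these summands thus has the form $D_sX+X'D_s$. Orthogonality at site $n$ gives $\|X\|,\|X'\|\le1$. The whole group contributes at most $2\sum_s\varphi(D_s)^{1/2}<2\delta$ in absolute value to $\varphi(V_n)$.

*Plans $s\in\mathcal T$ with $M_s<n$.* Their contribution is within $\delta$ of $\sum_{s\in\mathcal T,\,M_s<n}\varphi(v_sR_s)$. This sum converges as $n\to\infty$, because the $R_s$ are orthogonal and $|\varphi(v_sR_s)|\le\varphi(R_s)$.

*Plans $s\in\mathcal T$ with $c(s)<n\le M_s$.* Call these *active* at $n$, and let $W_n$ be the sum of their summands. By finite branching, the least length of an active plan tends to infinity with $n$. We show that $W_n$ converges strongly.

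Fix $K\ge1$. If $|t|=K$ and $s$ extends $t$, the eigenvalues of the $\kappa$'s give $\|v_s-v_tp_{t,s}\|\le1/K$. For large $n$, therefore,
$$\Big\|W_n-\sum_{t\in\mathcal T,\ |t|=K}v_tU_n^t\Big\|\le\frac1K,\qquad\text{where}\quad
U_n^t=\sum_{\substack{s\text{ extends }t\\ s\text{ active at }n}}p_{t,s}R_{s,n}.$$
It suffices to prove that each sequence of projections $(U_n^t)_n$ converges strongly.

Let $n>c(t)$, and take $n'>n$ so large that every plan $s''$ active at $n'$ has $c(s'')\ge n$. If such an $s''$ extends $t$, it has consecutive initial segments $s,s'$ extending $t$ with $c(s)<n\le c(s')$. Then $s$ is active at $n$, and
$$\|(1-U_n^t)p_{t,s''}\|\le\|(1-R_{s,n})\eta_{s'}\|\le\varepsilon_{|s'|}^{1/2}.$$
By orthogonality at site $n'$, it follows that $\lim_n\limsup_{n'}\|(1-U_n^t)U_{n'}^t\|=0$. Lemma 1.1 now applies.

Combining the three groups gives $\limsup\varphi(V_n)-\liminf\varphi(V_n)\le6\delta$. Since $\delta$ is arbitrary, the lemma follows. ∎

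**Proof of Theorem A(2).** Let $v=\lim V_n$. If $\psi(E_n^0)=1$, then $\psi(V_n)=0$. This gives the first hypothesis of Corollary 3.2.

Given $\tau$, choose a branch all of whose words come from $\tau$. Let $\varphi$ be the product state of letter $0$ at site $1$ and the vectors $\eta_t$ along the branch. The projections of the chosen words are independent under $\varphi$, with probabilities $\varepsilon_j$. Since $\sum\varepsilon_j=\infty$, we have $\varphi\in Z^s(\tau)$.

Let $s,t$ be consecutive on the branch, with $n\in J_t$. Then $V_n$ is the identity on the range of $p_{\emptyset,s}R_{s,n}$, and this projection has $\varphi$-value at least $1-\varepsilon_{|t|}$. Hence $\varphi(V_n)\ge1-2\varepsilon_{|t|}$, so $\varphi(v)=1$. Corollary 3.2 applies. ∎

## 5. A strongly affine projection outside the weak envelope

### 5.1. Construction

Now a plan $t$ of length $m$ is obtained from its parent $s$ by appending $m^2$ words $w_{kl}$, $1\le k,l\le m$. Put
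$$u_i=\{(k,l):k=i\text{ or }l=i\},\qquad\eta_t=m^{-1/2}\sum_{i=1}^m\theta_{t,u_i}.$$
The sets $u_i$ intersect pairwise, but each index $(k,l)$ belongs to at most two of them. So if an interval $I\subseteq J_t$ meets at most one of the word intervals, then
$$\omega_{\eta_t}\Big(\prod_{n\in I}E_n^{c(s)}\Big)\ge1-\frac2m. \tag{5.1}$$

Let $G$ be the Polish space of branches. For $g\in G$, let $\varphi_g$ be the product state of letter $0$ at site $1$ and the vectors $\eta_t$ along $g$. The map $g\mapsto\varphi_g$ is continuous. It is injective by (5.1), since at each distant site the most probable letter codes a long plan on $g$.

Let $p_s=E_1^0\prod_tP_{\eta_t}$, with $t$ ranging over the nonempty initial segments of $s$. This is a rank-one projection in $A_{[1,c(s)]}$.

**Lemma 5.1.** *For nonempty compact $C\subseteq G$, the set $K_C=\overline{\operatorname{co}}\{\varphi_g:g\in C\}$ is a closed face of the state space. Its support projection $e_C$ belongs to $\mathcal B^m(A)$, and $\|E_n^le_C\|\to0$ for each fixed letter $l$.*

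*Proof.* Put $U_n=\sum_sp_sE_n^{c(s)}$, where $s$ ranges over the parents of those plans $t$ on branches in $C$ for which $n\in J_t$. By compactness, the least length of these $s$ tends to infinity. By (5.1), $\varphi(U_n)\to1$ uniformly on $K_C$.

Conversely, suppose $\varphi(U_n)\to1$. For each $s$ in the sum, choose $g_s\in C$ through $s$. For local $a\in A$ and large $n$,
$$U_naU_n=\sum_s\varphi_{g_s}(a)\,p_sE_n^{c(s)}.$$
Applying $\varphi$ shows that $\varphi\in K_C$. Thus $K_C=\{\varphi:\varphi(U_n)\to1\}$, which is a face.

A closed face of the state space of a separable unital C\*-algebra has the form $\{\varphi:\varphi(e)=1\}$, where the projection $e$ is the limit of a decreasing sequence in $A_+$ [11, §§3.10–3.11]. Finally, $\|(1-U_n)e_C\|\to0$, while $E_n^lU_n=0$ for large $n$. ∎

The family $(e_C)$ is upward directed. Define
$$y=\sup_Ce_C,\qquad z_N=\sum_{l=1}^N\prod_{n\ge N}E_n^l,\qquad z=\sup_Nz_N .$$
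Each $z_N$ is a decreasing limit of projections of $A$. The $z_N$ increase, and $z_N$ commutes with $A_{[1,N-1]}$. So $z$ is a central projection in $\mathcal B^m(A)$. Lemma 5.1 gives $yz=0$. Our projection is
$$f=y+z.$$

**The distance to $\mathcal B^w(A)$.** Suppose $\psi(E_n^0)=1$ for infinitely many $n$. Then $\psi(z)=0$, and $\psi(y)=0$ by Lemma 5.1.

Given $\tau$, choose a branch $g$ all of whose words come from $\tau$. At each step $t$, the projection
$$\bigvee_{i=1}^m\ \prod_{(k,l)\in u_i}P_{w_{kl}}$$
fixes $\eta_t$. For any given $N$, it belongs to $\mathcal Q_N^w$ at all sufficiently late steps. Thus $\varphi_g\in Z^w(\tau)$, and $\varphi_g(f)=1$. By Corollary 3.2, $\operatorname{dist}(f,\mathcal B^w(A))\ge\frac12$.

### 5.2. The Baire class

For a nonempty compact convex set $K$ of states, define an upper semicontinuous function on the state space by
$$\rho_K(\psi)=\inf_{a\in A,\ 0\le a\le1}\Big(\psi(a)^{1/2}+\max_{\varphi\in K}\varphi(1-a)^{1/2}\Big).$$

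**Lemma 5.2.** *Let $e\in A^{**}$ be a projection.*

1. *If $K$ contains every state supported by $e$, then $\psi(e)^{1/2}\le\rho_K(\psi)$.*
2. *If $\varphi(1-e)\le\varepsilon$ on $K$, then $\rho_K(\psi)\le\psi(e)^{1/2}+\varepsilon^{1/2}$.*

*Proof.* For (1), use $\|e\|_\psi\le\|ea\|_\psi+\|e(1-a)\|$. Here $\|ea\|_\psi^2\le\psi(a)$ and $\|e(1-a)\|^2\le\|e(1-a)e\|\le\max_K\varphi(1-a)$.

For (2), consider the affine functions
$$a\longmapsto\lambda\big(\psi(a)-\psi(e)\big)+(1-\lambda)\big(\varphi(1-a)-\varepsilon\big),\qquad\lambda\in[0,1],\ \varphi\in K.$$
They form a convex set that is compact for pointwise convergence. By Kaplansky density, each has nonpositive infimum on $\{a\in A:0\le a\le1\}$. For each $\delta>0$, the minimax theorem therefore gives one $a$ at which all of them are at most $\delta$. Take $\lambda=0$ and $\lambda=1$, and let $\delta\to0$. ∎

Let $S$ be a nonempty finite set of plans of length $k\ge1$, and put $X_S=\{\varphi_g:g\text{ passes through }S\}$. Let $K_{S,N}$ be the closed convex hull of $X_S\cup\{\varphi:\varphi(z_N)=1\}$.

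**Lemma 5.3.** *Every $\varphi\in K_{S,N}$ satisfies $\varphi(f)\ge1-2/k$.*

*Proof.* First let $\varphi=\lim\varphi_{g_i}\in\overline{X_S}\setminus X_S$. The branches $g_i$ have no convergent subsequence. So there is a least level $m>k$ at which they take infinitely many values.

Pass to a subsequence in which the plans $t_i$ at that level have a common parent $s$ and $c(t_i)\to\infty$. We may also assume that each endpoint of each of the $m^2$ new word intervals is constant or tends to infinity. Choose $N_0$ beyond $c(s)$ and all constant endpoints.

For fixed $N_1\ge N_0$ and large $i$, the interval $[N_0,N_1]$ lies in $J_{t_i}$ and meets at most one word interval. Apply (5.1), let $i\to\infty$, and then let $N_1\to\infty$. This gives $\varphi(z)\ge1-2/k$.

A general $\varphi\in K_{S,N}$ is the barycenter of a probability measure on the compact set $\overline{X_S}\cup\{\psi:\psi(z_N)=1\}$. By the Lusin–Souslin theorem, $X_S$ is Borel and the part of the measure on $X_S$ pulls back to $G$. The pullback is carried by an increasing union of compact sets $C_i$.

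The projection $e=z+\sup_ie_{C_i}$ belongs to $\mathcal B^m(A)$ and satisfies $\psi(e)\ge1-2/k$ almost everywhere. The barycentric formula for $e$ gives $\varphi(f)\ge\varphi(e)\ge1-2/k$. ∎

We claim that
$$\psi(f)^{1/2}=\sup_{k,S,N}\Big(\rho_{K_{S,N}}(\psi)-\sqrt{2/k}\Big). \tag{5.2}$$
The inequality $\ge$ follows from Lemmas 5.2(2) and 5.3.

For the converse, fix $C,N,k$, and let $S$ be the finite set of level-$k$ plans on branches in $C$. Since $z$ is central, a state supported by $e_C+z_N$ is a convex combination of states supported by $e_C$ and by $z_N$. It therefore lies in $K_{S,N}$. Lemma 5.2(1) gives $\psi(e_C+z_N)^{1/2}\le\rho_{K_{S,N}}(\psi)$. Let $k\to\infty$ and take the supremum over $C,N$.

The supremum in (5.2) is countable. So on the state space $f$ is an increasing limit of upper semicontinuous functions, and hence is of Baire class two. In particular, $y=f-z$ is Borel there.

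### 5.3. The barycentric formula

Let $\nu$ be a probability measure on the state space, with barycenter $\varphi$. Each $e_C$ satisfies the barycentric formula, so
$$\varphi(y)=\sup_C\int\psi(e_C)\,d\nu(\psi)\le\int\psi(y)\,d\nu(\psi).$$

By Lemma 5.2, $\psi(e_C)^{1/2}=\rho_{K_C}(\psi)$. For fixed $a$, the function $C\mapsto\max_{g\in C}\varphi_g(1-a)$ is continuous on the Polish space of nonempty compact subsets of $G$. Hence $(\psi,C)\mapsto\psi(e_C)$ is upper semicontinuous.

Fix $\delta>0$. The set $\{(\psi,C):\psi(e_C)>\psi(y)-\delta\}$ is Borel, and all its sections over states are nonempty. The Jankov–von Neumann theorem gives a $\nu$-measurable selection $\psi\mapsto C(\psi)$. By Lusin's theorem, it is continuous on a compact set $L$ with $\nu(L)>1-\delta$. Then $C=\bigcup_{\psi\in L}C(\psi)$ is compact, and
$$\varphi(y)\ge\int\psi(e_C)\,d\nu(\psi)\ge\int\psi(y)\,d\nu(\psi)-2\delta .$$
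So $y$, and therefore $f$, is strongly affine on the state space.

It remains to pass to the dual ball. The map $(\lambda,\psi_1,\psi_2)\mapsto\lambda\psi_1-(1-\lambda)\psi_2$, for $\lambda\in[0,1]$ and states $\psi_i$, is a continuous surjection from a compact metric space onto the self-adjoint dual ball. The composition of $f$ with this map is Borel, so $f$ is Borel on that ball by Souslin's theorem. Lifting measures and applying the barycentric formula to the two weighted marginals shows that $f$ is strongly affine there.

By [8, Theorem 1.1], a strongly affine element of a bidual is of Baire class $\alpha$ on the dual ball if it is so on the closure of the extreme points. For the Banach space $A_{sa}$, that closure is contained in the union of the state space and its negative. So $f$ is of class two on the self-adjoint ball. Taking real and imaginary parts of functionals gives both properties on the complex ball. This completes the proof of Theorem A(3). ∎

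## 6. Proof of Theorem B

Let $T$ be a completely positive contraction between separable C\*-algebras. Then $T^{**}$ preserves monotone and weak sequential limits. It preserves strong sequential limits by the Kadison–Schwarz inequality. Since $T^*$ is a continuous affine map between dual balls, $T^{**}$ also preserves strong affinity and Baire classes. Thus it respects all four envelopes. The statement about $\mathcal B^a$ holds for every bounded linear map, by scaling.

**Algebras not of type I.** Let $D$ be the CAR algebra. By Glimm's theorem [11, Theorem 6.7.3], there are a C\*-subalgebra $B\subseteq A$ and a projection $q\in A^{**}$ commuting with $B$ such that $qAq=qB\cong D$. Compression defines a completely positive contraction $\Theta:A\to D$ whose restriction to $B$ is a surjective \*-homomorphism.

Since $D$ is separable and nuclear, the Choi–Effros lifting theorem [4] gives a completely positive contraction $\iota:D\to B\subseteq A$ with $\Theta\iota=\mathrm{id}$. Therefore
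$$\iota^{**}(x)\in\mathcal B^s(A)\setminus\mathcal B^m(A),\qquad
\iota^{**}(v)\in\mathcal B^w(A)\setminus\mathcal B^s(A),\qquad
\iota^{**}(f)\in\mathcal B^a(A)\setminus\mathcal B^w(A).$$
Indeed, membership in the smaller envelope would contradict Theorem A after applying $\Theta^{**}$. The last element is of Baire class two.

**Algebras of type I.** Pedersen's theorem gives $\mathcal B^m(A)=\mathcal B^w(A)$. We include the routine argument for the remaining equality.

There is a countable composition series $(I_\alpha)$ such that each $J=I_{\alpha+1}/I_\alpha$ is generated as an ideal by a positive element $a$ with $C=\overline{aJa}$ commutative [11, §6.1]. Write $J^{**}=z_\alpha A^{**}$ with $z_\alpha$ a central projection. Then $z_\alpha\in\mathcal B^w(A)$ and $J=z_\alpha I_{\alpha+1}\subseteq\mathcal B^w(A)$.

Let $h\in\mathcal B^a(A)$ and $b,b'\in J$. The bounded map $A\to C$, $u\mapsto abub'a$, shows that $abhb'a\in\mathcal B^a(C)$. For commutative separable $C$, both $\mathcal B^a(C)$ and $\mathcal B^w(C)$ consist of the bounded Borel functions on the spectrum. Hence $abhb'a\in\mathcal B^w(A)$.

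The span of $JaJ$ is dense in $J$, so $JhJ\subseteq\mathcal B^w(A)$. A sequential approximate unit of $J$ now gives $z_\alpha h\in\mathcal B^w(A)$. Summing over the countably many $\alpha$ gives $h\in\mathcal B^w(A)$. ∎
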